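\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bd}{\mathrm{bd}}
\newcommand{\eps}{\varepsilon}

\title{Cycles and Tree Structure of Random Polyominoes\\ on the Honeycomb and Square Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A uniformly random polyomino of area $n$ has a number of holes proportional to $n$.
We prove that none of them is macroscopic. With probability tending to one, every
$2$-connected block, and hence every cycle and every hole, has diameter at most
$n^{1/2-\eta}$, where $\eta>0$ is an absolute constant. Rescaled by its own diameter,
the polyomino is therefore close to a tree in the Gromov--Hausdorff sense. This establishes,
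in the plane, the geometric form of the prediction of Lubensky and Isaacson that cycles are
irrelevant for lattice animals. The results hold for hexagonal and square cells, for fixed
and free polyominoes, and without any convexity assumption.
\end{abstract}

\section{Introduction}

Tile the plane by regular hexagons or by squares, and call two cells \emph{adjacent} when
they share a side. A \emph{polyomino} is a finite, nonempty, connected set of cells, and its
\emph{area} is its cardinality. We regard a polyomino $A$ as a graph, with distance $d_A$.
A \emph{block} of $A$ is a maximal connected subgraph without a cut vertex, and $\bd(A)$
denotes the largest diameter of a block. Every cycle lies in a block. A \emph{hole} is a finite
connected component of the set of empty cells; on the square lattice, empty cells with a common
corner are considered connected. Every hole is surrounded by a cycle of $A$.

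Polyominoes can be counted exactly when they are subject to convexity constraints. For instance,
Gouyou-Beauchamps and Leroux \cite{GL} enumerate the convex ones on the honeycomb lattice,
together with their symmetry classes. For unrestricted polyominoes, and for benzenoids
\cite{VGJ}, no formula is known, and the accepted description comes from polymer physics.
Lubensky and Isaacson \cite{LI} predicted in 1979 that cycles are \emph{irrelevant}: seen from
far away, a large lattice animal should be a tree. This is the reason why animals and trees are
both used as models of branched polymers, and simulations support it \cite{HNG}.

On a small scale the prediction is false. A typical animal has a positive density of cycles
\cite{MSW}, and Madras's pattern theorem \cite{M99} gives a positive density of holes. Animals
with a \emph{fixed} number of cycles or holes have been studied \cite{SW,GJWE}, but they form an
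exponentially small minority. Extremal questions on holes are treated in \cite{KR}, and the lace
expansion applies to bond animals in high dimensions \cite{HS}. We know of no earlier result that
excludes, in a uniformly random planar polyomino, a hole or a cycle as wide as the polyomino
itself.

Our aim is to exclude them. Let $a_n$ be the number of polyominoes of area $n$ up to translation,
let $A_n$ be one of them chosen uniformly at random, and put $\delta=1/1000$.

\begin{theorem}\label{main}
On both lattices, for every $\eps>0$ there is a constant $C$ such that, for all $n,L\ge1$,
\[
\Pr\big(\bd(A_n)\ge L\big)\le C\Big(\frac{n^{1+\eps}}{L^{2+\delta}}+\frac1n\Big).
\]
\end{theorem}

The value of $\delta$ has not been optimized. What matters is that it is positive, because a
polyomino of area $n$ is only guaranteed to have diameter at least $\sqrt n-1$.

\begin{corollary}\label{cor}
Let $\eta=1/5000$. With probability tending to one:
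\begin{enumerate}
\item[(i)] every block, cycle and hole of $A_n$ has Euclidean diameter $O(n^{1/2-\eta})$, and
contains $O(n^{1-2\eta})$ cells;
\item[(ii)] every breadth-first spanning tree $T$ of $A_n$ satisfies
$d_{A_n}\le d_T\le d_{A_n}+2n^{1/2-\eta}$.
\end{enumerate}
In particular, after division by its diameter, $A_n$ is at Gromov--Hausdorff distance
$O(n^{-\eta})$ from a tree. The same holds for uniformly random \emph{free} polyominoes, that is,
polyominoes taken up to rotation and reflection.
\end{corollary}

The proof is a double counting, of the kind used for self-avoiding walks in \cite{DH}.
A cycle of diameter $L$ can be opened at about $L$ places, whereas a typical polyomino has at most
about $n/L^{1+\delta}$ places where such a cycle could be closed again (Section~\ref{s:reg}).
There are three obstacles. The cycle may be thick; Lemma~\ref{sep} shows that boundedly many
cells suffice to cut it. Removing these cells may disconnect the polyomino;
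Section~\ref{s:open} repairs this by using planarity, and Section~\ref{s:narrow} then excludes
large cycles that have no shortcuts. Finally, a large block may be a long chain of small cycles;
this case is treated in Section~\ref{s:block}.

Throughout, $n$ is large and logarithms are natural. Constants, including those implied by
$O(\cdot)$, depend only on the lattice and on $\eps$.

\section{Preliminaries}

\subsection{The two lattices}

We index the cells by $\mathbb Z^2$. Adjacent cells differ by $\pm(1,0)$ or $\pm(0,1)$, or, for
hexagons, also by $\pm(1,-1)$. The adjacency graph of all cells is planar and has degree
$\Delta\in\{4,6\}$. Distance in this graph is called \emph{lattice distance}, to distinguish it
from $d_A$. The \emph{ring} of a cell $x$ consists of the $6$ or $8$ other cells having a point in
common with $x$. It is a cycle, it contains all neighbours of $x$, and it lies within lattice
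distance $2$ of $x$.

A polyomino of area $n$ occupies at least $\sqrt n$ rows or at least $\sqrt n$ columns, so its
diameter is at least $\sqrt n-1$. If it is cut into connected pieces, it is determined by the
shapes of the pieces and by one of $O(n^2)$ positions for each piece.

\subsection{The number of polyominoes}

Klarner's concatenation \cite{K} gives
\begin{equation}\label{super}
a_ma_n\le a_{m+n},\qquad a_n\le\lambda^n,\quad\text{where } \lambda=\lim a_n^{1/n}<\infty .
\end{equation}
Madras's ratio limit theorem (\cite[Theorem 2.2]{M99}; see also \cite{MP}) applies to both
lattices and states that
\begin{equation}\label{ratio}
a_{n+1}/a_n\longrightarrow\lambda .
\end{equation}
In the next lemma, the upper bound is due to Madras \cite{M95}, and the lower bound to Janse van
Rensburg \cite{J} for trees and to Bui \cite{B} for square polyominoes. We recall their arguments
in order to cover hexagonal cells.

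\begin{lemma}\label{count}
We have $\lambda^ne^{-O(\log^2n)}\le a_n=O(\lambda^nn^{-1/2})$.
\end{lemma}

\begin{proof}
At least half of the polyominoes of area $n$ have at least $\sqrt n$ rows, or the same is true
for columns; say rows. Take two of them, $P$ and $Q$. For each of at least $\sqrt n$ vertical
offsets at which they share a row, slide $Q$ in from the right until its lattice distance from $P$
is $2$, and add a cell $w$ adjacent to both. In the resulting polyomino, $w$ is the only cell whose
removal leaves components of area at most $n$, and $P,Q$ are unions of these components. Hence
$a_{2n+1}\ge2^{-\Delta-2}\sqrt n\,a_n^2$. For a small constant $c>0$, the numbers
$v_n=c\sqrt{n+1}\,a_n\lambda^{-n}$ thus satisfy $v_{2n+1}\ge v_n^2$. As they grow at most
polynomially, $v_n\le1$.

In a rooted tree of maximum degree $\Delta$ with more than $k$ vertices, some vertex has between
$k/\Delta$ and $k$ descendants, counting itself. Detach such subtrees repeatedly from a spanning
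tree of a polyomino of area $2n$, taking for $k$ the difference between $n$ and the number of cells
already detached. After $O(\log n)$ steps exactly $n$ cells have been detached, and the remainder
is connected. By (\ref{super}), $a_{2n}\le e^{O(\log^2n)}a_n^2$. For a large constant $C$, the
numbers $w_n=e^{C\log^2n}a_n$ therefore satisfy $w_{2n}\le w_n^2$ for large $n$. Iterating gives
$w_n^{1/n}\ge\lambda$.
\end{proof}

\subsection{Splits and separators}

A \emph{split} of $A$ is an ordered partition $(P,Q)$ of $A$ into two nonempty connected sets.
Two disjoint, nonempty, connected subsets of $A$ can always be enlarged to a split, by absorbing the
other cells one at a time. Two polyominoes of areas $k$ and $n-k$ can be placed in contact in at
most $\Delta k(n-k)$ ways, as noted in \cite{B}. By (\ref{super}), the mean number of splits of
$A_n$ is thus at most $\Delta n^3$, and
\begin{equation}\label{splits}
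\Pr(A_n\text{ has more than $n^4$ splits})\le\Delta/n .
\end{equation}

From now on we fix $0<\eps<1/100$ and put
\[
K=\lceil n^\eps\rceil,\qquad j=\lfloor4/\eps\rfloor .
\]
For $S,S'\subset W\subset A$, a \emph{separator of $S$ and $S'$ in $W$} is a subset of
$W\setminus(S\cup S')$ that meets every path from $S$ to $S'$ within $W$.

\begin{lemma}\label{sep}
Suppose that $A$ has at most $n^4$ splits, that $S,S'\subset W\subset A$, that $S$ and $S'$ are
connected, and that $d_A(S,S')\ge K$. Then $S$ and $S'$ have a separator in $W$ with at most $j$
cells.
\end{lemma}

\begin{proof}
Let $\kappa$ be the minimum size of a separator. By Menger's theorem there are $\kappa$ paths from
$S$ to $S'$ whose interiors are disjoint from one another and from $S\cup S'$. Each has at least
$K$ edges. Choose one edge on each path, give the part before it to $S$ and the part after it to
$S'$, and enlarge the two resulting sets to a split. Different choices give different splits.
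Hence $K^\kappa\le n^4$.
\end{proof}

\subsection{An averaging inequality}

The following is a discrete version of the classical estimate for the Marcinkiewicz integral
\cite[Chapter I]{St}.

\begin{lemma}\label{avg}
If $\mu_1,\dots,\mu_N$ are positive integers with sum $M$, then
\[
\sum_{1\le l<k\le N}\log\Big(1+\frac{\mu_l^2}{(\mu_{l+1}+\dots+\mu_k)^2}\Big)
\le8N\Big(1+\log\frac MN\Big).
\]
\end{lemma}

\begin{proof}
Put $t_l=\mu_1+\dots+\mu_l$, $E=\bigcup_{l=1}^N[t_l-1,t_l]$ and
$F(\tau)=\sup_{r>0}|E\cap[\tau,\tau+r]|/r$. Then $F\le1$, and Riesz's rising sun lemma gives
$|\{F>y\}|\le N/y$. Therefore
\[
\int_0^MF\le\int_0^1\min(M,N/y)\,dy=N\big(1+\log(M/N)\big).
\]
Fix $l$, and let $N_l(r)$ be the number of $k>l$ with $t_k-t_l\le r$. We have
$N_l(r)\le(r+u)F(t_l-u)$ for every $u\ge0$. The sum over $k$ in the statement equals
\[
\int_0^\infty N_l(r)\,\frac{2\mu_l^2}{r(r^2+\mu_l^2)}\,dr .
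\]
For $r\le\mu_l$ take $u=r$, and for $r>\mu_l$ average over $u\in[0,\mu_l]$. Each of the two ranges
contributes at most $4\int_{t_{l-1}}^{t_l}F$. It remains to sum over $l$.
\end{proof}

\section{Regular polyominoes}\label{s:reg}

\subsection{Contacts across a split}

Given a split $(P,Q)$, call a cell of $Q$ \emph{close} if it is within lattice distance $5$ of $P$.

\begin{lemma}\label{close}
At most $\lambda^ne^{-\log^3n}$ polyominoes of area $n$ have a split with $\log^4n$ or more close
cells.
\end{lemma}

\begin{proof}
Fix such a split $(P,Q)$ for each such polyomino, and put $m=\lceil\log^3n\rceil$. There are at
least $(\frac12\log n)^m$ sets $Y$ of $m$ close cells. Given $Y$, form $P^+$ by adding to $P$ a
shortest lattice path from $P$ to each cell of $Y$. Then $P^+$ and $Q$ are overlapping polyominoes
of total area at most $n+5m$. There are at most $(2n)^4\lambda^{n+5m}$ such pairs, up to a common
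translation.

We have $Y\subset P^+\cap Q$ and $|P^+\cap Q|\le5m$. Given the pair, there are thus at most
$2^{5m}$ choices for $Y$ and at most $(\Delta+1)^{5m}$ choices for the paths, and these determine
$P$. The number of polyominoes in question is at most $(2n)^4\lambda^n(C/\log n)^m$.
\end{proof}

\subsection{Long paths in the spanning tree}

Order the edges of the lattice lexicographically by their midpoints, and let $T(A)$ be the minimum
spanning tree of $A$ for this order. It commutes with translations. Moreover,
\begin{equation}\label{hered}
\text{if $Q$ is the vertex set of a subtree of $T(A)$, then that subtree is $T(Q)$.}
\end{equation}
Indeed, any other edge of $Q$ is the largest edge of the cycle that it closes in $T(A)$, and this
cycle lies in $Q$.

The trivial bound on the number of disjoint paths with $L$ cells is $n/L$. The next lemma improves
it by a power of $L$, and is the source of the exponent $\delta$. The idea is that a path with few
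cells hanging from it can be cut, in many ways, into pieces whose ends are easy to recognize. This
would produce more pieces than Lemma~\ref{count} allows.

\begin{lemma}\label{paths}
Let $L\ge n^{1/5}$ be an integer and let $m=\lceil nL^{-1-\delta}\rceil$. At most
$\lambda^ne^{-\log^3n}$ polyominoes $A$ of area $n$ have $m$ disjoint paths of $L$ cells in $T(A)$.
\end{lemma}

\begin{proof}
\emph{Weights.} Let $Q$ be a polyomino and root $T(Q)$ at a cell $o$. Start a random walk at $o$.
At a cell whose children carry subtrees of sizes $n_1,n_2,\dots$, the walk stops or moves to one of
the children, with probabilities proportional to $1,n_1^2,n_2^2,\dots$ respectively. Let $p_o(y)$
be the probability that it stops at $y$, and put
\[
f(Q,x,y)=|Q|^{-2/3}\cdot\frac1{|Q|}\sum_{o\in Q}p_o(x)\,p_o(y).
\]
Then $\sum_{x,y}f(Q,x,y)=|Q|^{-2/3}$. By Lemma~\ref{count},
\begin{equation}\label{kraft}
\sum_{Q,x,y}\lambda^{-|Q|}f(Q,x,y)\le C\sum_{k\ge1}k^{-7/6}=C_1<\infty .
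\end{equation}

\emph{Cuttings.} For each $A$ as in the statement, fix $m$ such paths, and divide $T(A)$ into $m$
subtrees containing one path each. Put $s=\lfloor\sqrt L\rfloor$ and $h=\lfloor s/2\rfloor-1$, so
that $hs\ge L/3$. Divide the first $(2h+1)s$ indices of each path $v_1,\dots,v_L$ into consecutive
intervals $I_0,J_1,I_1,\dots,J_h,I_h$ of length $s$.

A \emph{cutting} chooses, on each path and for each $t$, an index $c_t\in I_t$, and deletes the
edge $v_{c_t}v_{c_t+1}$. Each subtree falls into two outer pieces and $h$ inner pieces. We mark in
each piece the endpoints of the deleted edges. The weight of the cutting is the product of the
values of $f$ on its $mh$ marked inner pieces.

The polyomino and the cutting are determined by the marked pieces, the directions of the deleted
edges and the positions of the $m$ subtrees. An outer piece contributes
$\sum_{k\le n}ka_k\lambda^{-k}\le n^2$. Together with (\ref{kraft}), this gives
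\begin{equation}\label{upper}
\lambda^{-n}\sum_A\sum_{\text{cuttings}}\text{weight}\le n^{7m}(\Delta C_1)^{mh}.
\end{equation}

\emph{One inner piece.} Fix $A$ and choose the cutting uniformly at random. Let $\mu_i$ be the size
of the component of $v_i$ in its subtree after all edges of the path have been deleted. Consider
the inner piece $Q$ containing $v_{k'},\dots,v_k$, where $k'=c_{t-1}+1$ and $k=c_t$. Let $M$ be the
sum of the $\mu_i$ over $I_{t-1}\cup J_t\cup I_t$. Then $|Q|\le M$ and $M\ge3s$.

At least $s/4$ indices $i\in J_t$ are at distance at least $s/4$ from both ends of $J_t$. Take
$o=v_i$ for such an $i$. By (\ref{hered}), the walk takes place on the subtree spanned by $Q$. Its
first step is to $v_{i+1}$ with probability at least $(s/4M)^2$. From $v_l$, for $i<l<k$, it moves
to $v_{l+1}$ with probability at least $D^2/(D^2+\mu_l^2)$, where $D=\mu_{l+1}+\dots+\mu_k$. At
$v_k$ it stops with probability at least $\mu_k^{-2}$. Thus
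\[
\log\frac1{p_o(v_k)}\le2\log\frac{4M}s+2\log\mu_k
+\sum_{l<k}\log\Big(1+\frac{\mu_l^2}{(\mu_{l+1}+\dots+\mu_k)^2}\Big),
\]
where $l$ ranges over the three intervals. The right side does not depend on $o$.

The index $k$ is uniform among $s$ values. By Jensen's inequality, the mean of $2\log\mu_k$ is at
most $2\log(M/s)$. By Lemma~\ref{avg} with $N=3s$, the mean of the last sum is at most
$24\log(M/s)$. The same estimates hold for $v_{k'}$. Summing over the cells $o$, and using
$\log(4M/s)\le2.3\log(M/s)$, we obtain
\[
\mathbb E\log\frac1{f(Q,v_{k'},v_k)}
\le\frac23\log M+5\log\frac{4M}s+52\log\frac Ms
\le\frac23\log s+65\log\frac Ms .
\]

\emph{All the pieces.} The $mh$ numbers $M$ have sum at most $2n$, and $2n/(mhs)\le6L^\delta$.
There are at least $s^{mh}$ cuttings. Applying Jensen's inequality first to the random cutting and
then to the numbers $M$, we find that the total weight of the cuttings of $A$ is at least
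\[
\big(s^{1/3}(6L^\delta)^{-65}\big)^{mh}\ge\big(cL^{1/10}\big)^{mh}.
\]
By (\ref{upper}), the number of polyominoes $A$ is at most
$\lambda^n\big(n^7(CL^{-1/10})^h\big)^m$. Since $h\ge n^{1/10}/3$, this proves the lemma.
\end{proof}

\subsection{Long gaps}

A polyomino $A$ of area $n$ is \emph{regular} if each of its splits has fewer than $\log^4n$ close
cells and if, for every integer $L\ge n^{1/5}$, the tree $T(A)$ contains fewer than
$nL^{-1-\delta}$ disjoint paths of $L$ cells. Lemmas~\ref{count}, \ref{close} and \ref{paths} give
\begin{equation}\label{irr}
\Pr(A_n\text{ is not regular})=O(n^{-q})\quad\text{for every fixed }q .
\end{equation}

\begin{lemma}\label{gaps}
Let $A$ be regular of area $n$, and let $R\ge n^{1/4}$. The number of pairs $y,z\in A$ at lattice
distance at most $2$ with $d_A(y,z)>R$ is $O(nR^{-1-\delta}\log^4n)$.
\end{lemma}

\begin{proof}
Put $\ell=\lfloor R/2\rfloor$ and root $T(A)$. As long as the height exceeds $\ell$, take a deepest
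cell, go up $\ell$ generations, and detach the subtree rooted there. Each detached subtree contains
a path of $\ell+1$ cells, so $O(nR^{-1-\delta})$ edges are deleted. All the resulting parts have
diameter at most $R$. The tree path from $y$ to $z$ therefore uses a deleted edge. That edge
divides $T(A)$ into the two sides of a split, for which $z$ is close.
\end{proof}

\section{The opening of a cycle}\label{s:open}

When cells are removed from a cycle, the branches attached to them may fall off. The next lemma
attaches them again without closing the cycle.

\begin{lemma}\label{open}
Let $X$ be a subset of a polyomino $A$, and let $(P,Q)$ be a split of one component of
$A\setminus X$. Suppose that every cell of $X$ is adjacent to both $P$ and $Q$. Then one can add to
$A\setminus X$ some cells, not in $A$ and lying in the rings of cells of $X$, so as to obtain a
polyomino $A'$ with the following property. There is a split $(P',Q')$ of $A'$, with
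$P\subset P'$ and $Q\subset Q'$, such that every edge between $P'$ and $Q'$ joins $P$ to $Q$.
\end{lemma}

\begin{proof}
Say that a cell \emph{touches} a set if it belongs to it or is adjacent to it. We start from
$P'=P$, $Q'=Q$ and enlarge these sets, keeping them connected, disjoint from each other and from
$X$, and with no new edge between them. We also maintain that each component of $A\setminus X$
is either contained in $P'\cup Q'$ or has no cell touching it. Components of the second kind are
called \emph{stray}.

Suppose that there is a stray component. One of its cells $c$ is adjacent to some $x\in X$. Go
around the ring of $x$ from $c$, in both directions, until the first cells $y_1,y_2$ that touch
$P'\cup Q'$. They do not belong to $P'\cup Q'$, since their predecessors do not touch it. They are
distinct, since the ring contains a cell of $P$. Let $I$ be the arc strictly between them that
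contains $c$.

If $y_1$ and $y_2$ each touched both $P'$ and $Q'$, then each of $x,y_1,y_2$ would be adjacent to
each of the disjoint connected sets $P',Q',I$. This would give a $K_{3,3}$ minor in a planar graph.
So one of them, say $y_1$, touches only one of the two sets, say $P'$. Add to $P'$ the set
$I\cup\{y_1\}$, and every stray component having a cell that touches it. None of these cells
touches $Q'$. In particular none belongs to $X$, and all the conditions are preserved.

The number of stray components has decreased. When none is left, take $A'=P'\cup Q'$.
\end{proof}

The area changes by at most $8|X|$. Given $A'$ and $X$, there are at most $2^{8|X|}$ possibilities
for $A$.

\section{Narrow polyominoes}\label{s:narrow}

For $u\in A$ and $r\ge0$, the cells at distance $r$ from $u$ that lie in a given component of
$\{y:d_A(u,y)\ge r\}$ form a \emph{layer}. Layers are a standard tool for approximating graphs by
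trees \cite{CD}. We call $A$ \emph{$\rho$-narrow} if all its layers, for all $u$ and $r$, have
diameter at most $\rho$ for $d_A$.

\begin{proposition}\label{narrow}
For integers $\rho$ with $n^{0.3}\le\rho\le n$,
\[
\Pr(A_n\text{ is not $\rho$-narrow})=O\big(n^{1+2\eps}\rho^{-2-\delta}+n^{-1}\big).
\]
\end{proposition}

By (\ref{splits}), it suffices to count the polyominoes $A$ that are not $\rho$-narrow and have at
most $n^4$ splits. The proof occupies the rest of this section.

\subsection{Local separators}

For each such $A$, fix $u$, $r$ and two cells $v,v'$ of one layer with $d_A(v,v')>\rho$. Note that
$r>\rho/2$. Fix geodesics $\alpha$ from $u$ to $v$ and $\alpha'$ from $u$ to $v'$, and a path $\pi$
from $v'$ to $v$ that stays at distance at least $r$ from $u$.

Let $t$ be a multiple of $K$ in $[r-\rho/4,\,r-\rho/8]$. There are at least $\rho/(9K)$ choices.
Put $w=\alpha(t)$, and let $B(R)$ be the ball of radius $R$ about $w$ in $A$. We have
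$d_A(w,\pi)\ge\rho/8$. Also $d_A(w,\alpha'(t'))$ is at least $|t-t'|$, and at least
\[
d_A(v,v')-(r-t)-(r-t')\ge\rho/2-|t-t'| ,
\]
so it is at least $\rho/4$. Thus $B(\rho/10)$ misses $\alpha'\cup\pi$.

For $K\le R\le\rho/10$, let $\kappa(R)$ be the minimum size of a separator in $B(R)$ of the segments
$\alpha[t-R,t]$ and $\alpha[t+K,t+R]$. By Lemma~\ref{sep}, $1\le\kappa(R)\le j$. A separator for a
larger radius, intersected with $B(R)$, is a separator for $R$. In particular $\kappa$ is
nondecreasing.

Put $M=2000j^2$ and $R_0=\lfloor\rho/(10M^j)\rfloor$. For some $R=M^iR_0$ with $0\le i<j$ we have
$\kappa(R)=\kappa(MR)$. Let $X$ be a minimum separator for the radius $MR$. Since $X\cap B(R)$ has
at least $\kappa(R)=|X|$ cells, $X$ lies in $B(R)$ and is also a minimum separator for $R$. Let $U$
and $V$ be the components of $B(R)\setminus X$ containing $\alpha(t)$ and $\alpha(t+K)$. They have
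the following properties.

\begin{enumerate}
\item[(a)] \emph{Every cell of $X$ is adjacent to $U$ and to $V$.} This follows from minimality.
\item[(b)] \emph{The set $X$ meets $\alpha$, and only strictly between $\alpha(t)$ and
$\alpha(t+K)$.} This holds because $\alpha$ is a geodesic. Hence $A$ and $X$ determine $t$.
\item[(c)] \emph{The sets $U$ and $V$ lie in the same component $H$ of $A\setminus X$, and
$d_H(U,V)>(M-1)R$.} They are joined through $\alpha$, $\alpha'$ and $\pi$, and every path joining
them in $A\setminus X$ leaves $B(MR)$.
\item[(d)] \emph{The graph $U$ has diameter at most $D=3(\Delta j+1)R$.} Following a geodesic to
$w$ until it is about to hit $X$, we see that each cell of $U$ is within distance $R$, in $U$, of
$w$ or of a neighbour of $X$. So $U$ is covered by $\Delta j+1$ balls of radius $R$, and a geodesic
of $U$ has at most $2R+1$ cells in each of them.
\end{enumerate}

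\subsection{The opened polyomino}

Let $Z$ be the set of cells of $H$ within lattice distance $3$ of $X$, so that $|Z|\le37j$. For
$y\in H$ put $\varphi(y)=d_H(U,y)$. Since $(M-1)R>37j(2D+3)$, there is an integer
$h\in[0,(M-1)R)$ such that
\begin{equation}\label{level}
|\varphi(y)-h|>D+1\quad\text{for all }y\in Z .
\end{equation}
By (c), $V$ lies in a component $Q$ of $\{\varphi>h\}$. The set $P=H\setminus Q$ is connected and
contains $U$, and each of its cells adjacent to $Q$ has $\varphi=h$. By (a), Lemma~\ref{open}
applies. It gives a polyomino $A'$ and a split $(P',Q')$.

Choose a cell of $X$, with neighbours $y\in U$ and $z\in V$. Let $B'$ be the ball of radius $D$
about $y$ in $A'$. We claim that
\begin{equation}\label{ball}
U\subset B'\subset P' .
\end{equation}
The first inclusion is (d). If the second fails, some path of length at most $D$ in $A'$ goes from
$y$ to a cell of $H$ with $\varphi=h$. Consider the longest final portion of this path that stays
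in $H$. It begins at $y$ or next to an added cell, because the other components of $A\setminus X$
are not adjacent to $H$. In both cases it begins in $Z$, which contradicts (\ref{level}).

Since $V\subset Q'$, it follows that $d_{A'}(y,z)>D\ge R_0$. It also follows that $V$ lies in the
component $Q''$ of $A'\setminus B'$ containing $z$. The split $(A'\setminus Q'',Q'')$ is determined
by $A'$, $y$, $z$ and $D$. By (a) and (\ref{ball}), every cell of $X$ is adjacent to a close cell
of this split.

\subsection{Counting}

We count the pairs $(A,t)$ that lead to a given $A'$. Suppose first that $A'$ is regular. By
Lemma~\ref{gaps}, there are $O(n\rho^{-1-\delta}\log^4n)$ choices for $(y,z)$. There are at most
$j$ choices for $D$, then $O(\log^{4j}n)$ choices for $X$, and then $O(1)$ choices for $A$. By (b),
these determine $t$. If $A'$ is not regular, there are still only $n^{O(1)}$ choices for $X$, and
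hence for $(A,t)$.

The area of $A'$ is $n+O(1)$, so by (\ref{ratio}) there are $O(a_n)$ possible polyominoes $A'$.
Using (\ref{irr}), the number $N$ of polyominoes $A$ under consideration satisfies
\[
N\cdot\frac{\rho}{9K}=O\Big(a_n\big(n\rho^{-1-\delta}\log^{4j+4}n+n^{-1}\big)\Big).
\]
This proves Proposition~\ref{narrow}.\qed

\section{The blocks of a narrow polyomino}\label{s:block}

A narrow polyomino may still have a long block, shaped like a ladder. We exclude this by opening
the block at several places at once.

\begin{proposition}\label{block}
For integers $\rho\ge n^{0.3}$ and $L\ge\rho n^{2\eps}$,
\[
\Pr\big(A_n\text{ is $\rho$-narrow and }\bd(A_n)\ge L\big)=O(n^{-1}).
\]
\end{proposition}

By (\ref{splits}) and (\ref{irr}), it suffices to count those polyominoes $A$ which, in addition,
are regular and have at most $n^4$ splits. For each of them, fix cells $u,v$ of one block with
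$d_A(u,v)\ge L$. Blocks are isometric subgraphs, so such cells exist. No third cell separates $u$
from $v$. Put
\[
k=\lceil4/\eps\rceil,\qquad \ell=\lfloor L/(5k)\rfloor ,
\]
so that $\ell$ is much larger than both $\rho$ and $K$.

\subsection{Successive separators}

For $0\le r\le L$, let $C_r$ be the component of $v$ in $\{y:d_A(u,y)\ge r\}$, and let $\Gamma_r$
be the corresponding layer. The sets $C_r$ decrease with $r$. For $r\ge1$, the pair
$(A\setminus C_r,C_r)$ is a split, and a path can enter or leave $C_r$ only through $\Gamma_r$.
Define the disjoint \emph{zones}
\[
Z_i=C_{(5i-4)\ell}\setminus C_{(5i-1)\ell},\qquad1\le i\le k .
\]

For each multiple $t$ of $K$ in $[(5i-3)\ell,(5i-2)\ell]$, fix a minimum separator of
$A\setminus C_t$ and $C_{t+K}$ in $A$. By Lemma~\ref{sep}, it has between $2$ and $j$ cells. These
separators lie in $Z_i$ and are pairwise disjoint.

Call $t$ \emph{clean} if all cells of $A$ within lattice distance $5$ of its separator belong to
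$Z_i$. If $t$ is not clean, its separator contains a close cell of one of the two splits that bound
$Z_i$. By regularity, this happens for at most $2\log^4n$ values of $t$. We can therefore choose
clean values $t_1,\dots,t_k$, one for each zone, in at least $(\ell/2K)^k$ ways. Let
$X_1,\dots,X_k$ be their separators, and let $X$ be their union.

By narrowness, two cells of $\Gamma_{5i\ell}$ are joined by a path of length at most $\rho$, and
such a path avoids all the zones. So $\Gamma_{5i\ell}$ lies in a single component $U_i$ of
$A\setminus X$, for $0\le i\le k$. We have $u\in U_0$ and $v\in U_k$. We claim that
\begin{equation}\label{adj}
\text{every cell of $X_i$ is adjacent to $U_{i-1}$ and to $U_i$.}
\end{equation}
Let $x\in X_i$. By minimality, some path from $u$ to $v$ meets $X_i$ only at $x$. Before $x$ it
avoids $C_{t_i+K}$, and after $x$ it stays in $C_{t_i}$. Consider its portion from the last visit
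to $\Gamma_{5(i-1)\ell}$ before $x$ to the first visit to $\Gamma_{5i\ell}$ after $x$. This portion
meets no zone other than $Z_i$, so it meets $X$ only at $x$. This proves (\ref{adj}).

\subsection{The opened polyomino}

Choose $x_i\in X_i$, and put $X_i'=X_i\setminus\{x_i\}$ and $X'=\bigcup_iX_i'$. By (\ref{adj}), the
cells $u$ and $v$ are connected in $A\setminus X'$ through $U_0,x_1,U_1,\dots,x_k,U_k$.

We apply Lemma~\ref{open} successively to $X_1',\dots,X_k'$. Since $t_i$ is clean, the cells added
at step $i$ can be adjacent only to one another and to cells of $Z_i$. Every zone other than $Z_i$
lies entirely in $A\setminus C_{t_i}$ or entirely in $C_{t_i+K}$. Consequently $X_i$ still
separates $u$ from $v$ in the polyomino $\widetilde A$ obtained after the first $i-1$ steps.

At step $i$, let $Q$ be the component of $v$ in $\widetilde A\setminus X_i$, and let $P$ be the
rest of the component of $v$ in $\widetilde A\setminus X_i'$. The set $P$ consists of $x_i$ and
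of components of $\widetilde A\setminus X_i$ adjacent to $x_i$, so it is connected. It contains $u$
and $U_{i-1}$, while $Q$ contains $U_i$ and $C_{t_i+K}$. By (\ref{adj}), the lemma applies. Every
edge between $P$ and $Q$ contains $x_i$, so after this step $x_i$ separates $u$ from $v$. The later
steps add cells only on the side of $v$.

We obtain a polyomino $A'\supset A\setminus X'$ in which each of $x_1,\dots,x_k$ separates $u$ from
$v$. Let $Q_i$ be the component of $v$ in $A'\setminus\{x_i\}$. By (\ref{adj}), every cell of
$X_i'$ is adjacent to a close cell of the split $(A'\setminus Q_i,Q_i)$.

\begin{lemma}\label{cuts}
Only $O(\rho)$ cells separate $u$ from $v$ in $A'$.
\end{lemma}

\begin{proof}
Let $c\ne u,v$ be such a cell. It also separates $u$ from $v$ in $A\setminus X'$, so it lies on a
fixed geodesic $\gamma$ from $u$ to $v$ in that graph. We show that $d_A(c,X')\le2\rho+1$.

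Suppose not. Let $u'$ and $v'$ be the first and last cells of $\gamma$ within distance $\rho+1$ of
$c$ in $A$. There is a walk in $A$ from $u'$ to $v'$ that avoids $c$: go back along $\gamma$ to
$u$, then to $v$ by a path avoiding $c$, then back along $\gamma$ to $v'$. Each excursion of this
walk outside the ball of radius $\rho+1$ about $c$ begins and ends in one layer of radius $\rho+1$
about $c$. Replace each excursion by a path of length at most $\rho$. The new walk avoids $c$ and
stays within distance $2\rho+1$ of $c$, so it avoids $X'$. Together with the two ends of $\gamma$,
it joins $u$ to $v$ in $A\setminus X'$ without using $c$, a contradiction.

Hence $c$ is within distance $2\rho+1$, in $A\setminus X'$, of one of the at most $\Delta jk$
neighbours of $X'$. The geodesic $\gamma$ has at most $4\rho+3$ cells in each of these balls.
\end{proof}

\subsection{Counting}

We count the tuples $(A,t_1,\dots,t_k)$ that lead to a given $A'$. If $A'$ is regular, there are
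$O(n^2)$ choices for $u$ and $v$. By Lemma~\ref{cuts}, there are then $O(\rho)$ choices for each
$x_i$, and then $O(\log^{4j}n)$ choices for each $X_i'$. This leaves $O(1)$ choices for $A$, and
the $t_i$ are determined. If $A'$ is not regular, there are $n^{O(1)}$ tuples.

The area of $A'$ is again $n+O(1)$. By (\ref{ratio}) and (\ref{irr}), the number $N$ of
polyominoes $A$ under consideration satisfies
\[
N\Big(\frac{\ell}{2K}\Big)^k=O\big(a_n\,n^2\rho^k\log^{4jk}n\big).
\]
Now $\ell/(2K)\ge c\rho n^\eps$ and $k\eps\ge4$, so $N=O(a_n/n)$. This proves
Proposition~\ref{block}.\qed

\section{Conclusion}

We can now prove Theorem~\ref{main}. The statement is trivial for $L<n^{1/3}$ and for $L>n$. For an
integer $L$ between these values, apply Propositions~\ref{narrow} and~\ref{block} with
$\rho=\lfloor Ln^{-2\eps}\rfloor$. This gives
\[
\Pr\big(\bd(A_n)\ge L\big)=O\big(n^{1+7\eps}L^{-2-\delta}+n^{-1}\big).
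\]
Since $\eps$ can be taken arbitrarily small, the theorem follows.

We turn to Corollary~\ref{cor}. As $(\frac12-\eta)(2+\delta)>1$, we have
$\bd(A_n)\le n^{1/2-\eta}$ with probability tending to one. Each cycle lies in a block and each
hole is surrounded by a cycle, which gives (i).

For (ii), let $o$ be the root of $T$ and let $y,z$ be two cells. In the tree of blocks and cut
vertices, the three routes between $o$, $y$ and $z$ meet at a single cell or in a block. Let
$o',y',z'$ be the cells of this meeting place nearest to $o,y,z$. The paths of $T$ from $y$ and
from $z$ to $o$ are geodesics of $A_n$, and both pass through $o'$. Writing $d$ for $d_{A_n}$, we
obtain
\[
d_T(y,z)\le d(y,y')+d(y',o')+d(o',z')+d(z',z)\le d(y,z)+2\,\bd(A_n).
\]
The Gromov--Hausdorff statement follows, because the diameter of $A_n$ is at least $\sqrt n-1$.
Finally, a free polyomino is an orbit of at most $12$ fixed ones. Passing to free polyominoes thus
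multiplies the probability of the event $\bd\ge L$ by at most $12$.

It follows that every subsequential Gromov--Hausdorff limit of the rescaled polyominoes is a real
tree. We do not prove that a limit exists, nor that polyominoes and lattice trees have the same
critical exponents, which is the stronger form of the prediction in \cite{LI}. The true order of
the largest hole also remains open, as does the analogue for polycubes, where Lemma~\ref{open} is
not available.

\end{document}
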